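# The boundary coarse Baum–Connes conjecture for asymptotically hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finn-Sell and Wright proved the boundary coarse Baum–Connes conjecture for bounded-degree graphs that look like trees on larger and larger balls. We replace trees by arbitrary uniformly hyperbolic graphs, and allow finitely many such factors together with a Hilbert space factor. The result follows from the Baum–Connes conjecture with arbitrary coefficients for ample hyperbolic groupoids, which we prove.

## 1. Introduction

Let $X$ be a uniformly discrete metric space of bounded geometry, with boundary groupoid $\mathcal G_\partial(X)=G(X)|_{\partial\beta X}$. The *boundary coarse Baum–Connes conjecture* [FW] asserts that
$$\mu:K^{top}_*(\mathcal G_\partial(X);A)\longrightarrow K_*(A\rtimes_r\mathcal G_\partial(X))$$
is an isomorphism for $A=\ell^\infty(X,\mathcal K)/C_0(X,\mathcal K)$. The target is the $K$-theory of the Roe algebra modulo ghosts.

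### Previous results

- Finn-Sell and Wright [FW] proved the conjecture for bounded-degree graphs of large girth and for box spaces of a-T-menable groups.
- Finn-Sell [F] extended this to spaces with a fibred coarse embedding into Hilbert space in the sense of [CWY]. He showed that $\mathcal G_\partial(X)$ then has a proper continuous function of negative type.
- For box spaces, the conjecture follows from the Baum–Connes conjecture with coefficients for the group [OY; FW, §2]. Lafforgue's theorem [L2] therefore covers box spaces of a hyperbolic group.
- Guo, Li and Wang [GLiW] proved its Roe algebra form for spaces coarsely embeddable in $\ell^p$, a class containing no expanders. For fibred embeddings into $\ell^p$ or Hadamard manifolds there are injectivity results; see [GLuW].

For hyperbolic groupoids, Tu [T1] proved injectivity of assembly. Lafforgue [L1] proved bijectivity for negatively curved foliations with *commutative* coefficients. The problem of arbitrary coefficients is raised in the introduction of [L2].

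### New results

A metric space is *$\delta$-hyperbolic* if all its quadruples satisfy
$$d(a,b)+d(c,e)\le\max\{d(a,c)+d(b,e),\ d(a,e)+d(b,c)\}+\delta.\tag{1}$$
A sequence $(X_n)$ of finite connected graphs of uniformly bounded degree is *asymptotically hyperbolic* if there are $\delta$ and $R_n\to\infty$ such that every $R_n$-ball in $X_n$, with the restricted metric, is $\delta$-hyperbolic. Large girth sequences satisfy this with $\delta=0$.

**Theorem A.** *The boundary coarse Baum–Connes conjecture holds for the coarse disjoint union of any asymptotically hyperbolic sequence.*

More generally, a *hyperbolic coordinate* on $X$ is a map $f$ to a possibly disconnected graph of bounded degree such that:

1. for each $R$ there is $R'$ with $d(fx,fx')\le R'$ for all but finitely many pairs with $d(x,x')\le R$;
2. there is $\delta$ such that, for each $R$, the ball $B(fx,R)$ is $\delta$-hyperbolic for all but finitely many $x$.

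The kernel $d(fx,fx')$ defines a continuous function $\ell_f$ on $\mathcal G_\partial(X)$.

**Theorem B.** *Let $f_1,\dots,f_k$ be hyperbolic coordinates on $X$, and let $\psi$ be a continuous function of negative type on $\mathcal G_\partial(X)$. If $\psi+\sum_i\ell_{f_i}$ is proper, then $\mu$ is an isomorphism for every coefficient algebra $A$.*

The case $k=0$ gives the result of [F], and hence both parts of the theorem of [FW]. Theorem A is the case $k=1$, $f_1=\mathrm{id}$, $\psi=0$.

Now let $\mathcal G$ be a Hausdorff ample groupoid (étale, with totally disconnected unit space). Assume its unit space $\Omega$ is compact, and write $\mathsf r,\mathsf s$ for range and source. A *hyperbolic $\mathcal G$-bundle* is a Hausdorff $\mathcal G$-space $\mathcal Y$ whose anchor map is a local homeomorphism, with a continuous section $o$ and a continuous invariant function $d:\mathcal Y\times_\Omega\mathcal Y\to\mathbb N$, such that:

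- each fibre $Y_u$ is a connected $\delta$-hyperbolic graph of degree at most $D$ with path metric $d$, where $\delta,D$ are independent of $u$;
- each set $\bigcup_uB(o(u),R)$ is compact.

Put $\ell_{\mathcal Y}(g)=d(o(\mathsf rg),\,g\,o(\mathsf sg))$.

**Theorem C.** *Let $\mathcal G$ be a $\sigma$-compact Hausdorff ample groupoid with compact unit space. Suppose that $\psi+\sum_{i=1}^k\ell_{\mathcal Y_i}$ is proper, for some hyperbolic $\mathcal G$-bundles $\mathcal Y_i$ and some continuous function $\psi$ of negative type. Then $\mathcal G$ satisfies the Baum–Connes conjecture with arbitrary coefficients.*

Taking $\mathcal Y=\mathcal G$, this applies whenever $\mathcal G$ has a compact open generating set with uniformly hyperbolic Cayley graphs. Lafforgue's theorem for hyperbolic groups is the case where $\Omega$ is a point; we do not use it. We do not treat non-ample groupoids.

### Examples and sharpness

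1. Let $M_n$ be closed manifolds of fixed dimension, with curvature in $[-b,-1]$ and injectivity radius tending to infinity. Take maximal $1$-separated sets and join points at distance at most $3$. The lifted graphs have bounded degree and are uniformly quasi-isometric to CAT$(-1)$ spaces, so Theorem A applies. No common group or universal cover is required.

2. Theorem B applies to coarse disjoint unions of arbitrary subsets of $X_n^0\times\dots\times X_n^k$, where $\bigsqcup X_n^0$ has bounded geometry and a fibred coarse embedding into Hilbert space, and the other sequences are asymptotically hyperbolic.

   For instance, take a box space of a cocompact lattice $\Gamma<Sp(2,1)$. Multiply it termwise by cubic graphs of large girth in which one edge is subdivided $n$ times. By property (T), the result contains expanders and has no fibred coarse embedding into Hilbert space [F]. It is not coarsely equivalent to a box space, since its limit spaces $\Gamma\times T_3$ and $\Gamma\times\mathbb Z$ are not quasi-isometric [KKL].

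3. Uniformity of $\delta$ cannot be dropped. In the counterexample of [FW, §5], every limit space is a finite graph or a Cayley graph of $SL_2(\mathbb Z)$, and so is hyperbolic.

### Method and quoted results

We follow the strategy of [L2], which uses ideas of Higson and Julg: conjugate the Rips complex by the exponential of a smoothed distance, in a norm of slow exponential growth. Two changes make the argument short and uniform over families of graphs. The contracting homotopy need not be equivariant modulo compact operators. Also, the norm is a supremum over words of operators, rather than a Hilbert norm.

Section 2 builds on Cannon's cone types and Ozawa's Schur multiplier estimates [O]. The averaging in Section 3 is modelled on [M, MY]. The use of a convex $\mathcal G$-space is due to Higson [H].

Besides standard hyperbolic geometry [GH], Banach algebra $K$-theory and groupoid descent [LG], we use three results. In them, $\mathcal G$ is second countable, Hausdorff and ample, with compact unit space.

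**(Q1)** [T2] If $\mathcal G$ has a proper continuous function of negative type, it satisfies the Baum–Connes conjecture with coefficients.

**(Q2)** [STY, Lemma 4.1] Let $Z$ be a compact $\mathcal G$-space and $A$ a $\mathcal G\ltimes Z$-algebra. Assembly is bijective for $(\mathcal G\ltimes Z,A)$ if and only if it is bijective for $(\mathcal G,A)$.

**(Q3)** [B, Theorem 7.10] A morphism of separable $\mathcal G$-algebras that induces isomorphisms on $KK_*^H(C(H^{(0)}),-)$ for all compact open subgroupoids $H$ induces an isomorphism on $K_*^{top}(\mathcal G;-)$.

## 2. Kernels on a hyperbolic graph

In Sections 2–4, $Y$ is a connected $\delta$-hyperbolic graph of degree at most $D$, where $\delta\ge1$ and $D\ge 2$ are integers. **Constants depend only on $\delta$, $D$, indicated parameters and the bounds in the hypotheses, and never on $Y$ itself.**

Write $(a|b)_z=\frac12(d(a,z)+d(b,z)-d(a,b))$. We use the Morse lemma and these standard facts:

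- $(a|b)_z\ge\min\{(a|c)_z,(c|b)_z\}-\delta/2$;
- $(a|b)_z\le d(z,[a,b])\le(a|b)_z+C$;
- points of $[z,a]$ and $[z,b]$ at the same distance $t\le(a|b)_z$ from $z$ are at most $2\delta$ apart.

Let $\Delta\supset Y$ be the set of *simplices*, that is, nonempty subsets of diameter at most $4\delta$. Fix a total order on $Y$ and a root $\omega\in Y$. Distances and Gromov products involving a simplex refer to its first vertex. We also put
$$n_y(\sigma)=\max_{a\in\sigma}d(y,a).$$

Vertices $y,y'$ have the same *$R$-type at $z$* if $d(y,\cdot)-d(y',\cdot)$ is constant on $B(z,R)$. There are at most $C_R$ types at each vertex.

**Lemma 1.** *Given $c$, the following holds for all sufficiently large $R$. If $y\ne y'$ have the same $R$-type at $z$, then both are at distance at least $R$ from $z$, and $d(y,\cdot)-d(y',\cdot)$ is constant on $\{v:(y|v)_z\le c\}$.*

*Proof.* If $d(y,z)<R$, one step from $y$ towards $y'$ changes the difference inside $B(z,R)$, a contradiction. The same applies to $y'$.

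The vertex of $[z,y]$ at distance $R$ from $z$ also lies on a geodesic $[z,y']$, so $(y|y')_z\ge R$. Hence $(y|v)_z\le c$ implies $(y'|v)_z\le c+\delta$. Geodesics from both $y$ and $y'$ to $v$ therefore meet $B(z,R)$. So $d(y,v)=\min_{w\in B(z,R)}(d(y,w)+d(w,v))$, and likewise for $y'$. ∎

A *kernel* is a function on $\Delta\times\Delta$. Functions on $Y\times Y$ or $Y\times\Delta$ are extended using first vertices. A *$c$-cut at $z$* is a pair $U,V\subset\Delta$ with $(u|v)_z\le c$ for all $u\in U$, $v\in V$.

A kernel is *tame* if, for each $c$, its restrictions to the products $U\times V$ of $c$-cuts have uniformly bounded rank. It is *rational* if it equals $\phi/\phi'$, with $\phi,\phi'$ tame and
$$C^{-1}(d+1)^k\le\phi'\le C(d+1)^k$$
for some $k\ge0$. Both classes are closed under sums, pointwise products, and precomposition in either variable with a map of bounded displacement.

By Lemma 1, two points of $U$ with the same $R'$-type at $z$, for $R'$ large, have distance functions that differ by a constant on the $R$-neighbourhood of $V$. Thus $d$ is tame. So is every *type kernel*, meaning a kernel $\phi(y,\sigma)$ that depends on $y$ only through its $R$-type at $\sigma$, for a fixed $R$.

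The Schur norm $\|\phi\|_S$ is the infimum of $\sup\|p(u)\|\sup\|q(v)\|$ over Hilbert space factorizations $\phi(u,v)=\langle p(u),q(v)\rangle$. It is a complete submultiplicative norm, and it does not increase under pullback by arbitrary maps. Define the *label* of a pair by
$$\lambda(u,v)=\big(d(u,v),\ d(\omega,u)-d(\omega,v)\big)\in\mathbb Z^2,$$
and put
$$\|\phi\|_{[n]}=\sup_j\|\phi\,1_{\lambda=(n,j)}\|_S,\qquad\|\phi\|_*=\sup_n\|\phi\|_{[n]}.$$

**Lemma 2.** *A rational kernel satisfies $\|\phi\|_{[n]}\le C\sup_{d(u,v)=n}|\phi(u,v)|$.*

*Proof.* Let $\Sigma=\{\lambda=(n,j)\}$, and discard points that do not occur in $\Sigma$. On chosen geodesics to $\omega$, let $z(u)$ be at distance $\lceil(n+j)/2\rceil$ from $u$, and let $z'(v)$ be at distance $\lceil(n-j)/2\rceil$ from $v$.

For $(u,v)\in\Sigma$, both vertices are at distance $\lfloor(u|v)_\omega\rfloor$ from $\omega$. They are therefore at most $2\delta$ apart, and the Gromov product of $u,v$ at either of them is at most $2\delta$.

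Partition the points $u$ according to $z(u)$ and the $R$-type of $u$ there, with $R$ large. Partition the points $v$ similarly. By Lemma 1, replacing one member of a pair in $\Sigma$ by an equivalent point preserves its label. So $\Sigma$ is a disjoint union of finite rectangles $U\times V$. Each is a $2\delta$-cut, and each point occurs in at most $C$ of them.

A matrix of rank $k$ with entries bounded by $M$ has Schur norm at most $kM$. Indeed, choose a $k\times k$ minor of maximal modulus. Cramer's rule then writes every row as a combination of $k$ fixed rows, with coefficients of modulus at most $1$. Taking direct sums of these factorizations over the rectangles proves the lemma for tame kernels, with a constant linear in the rank.

For a denominator $\phi'$, choose $M$ such that $\chi=1-\phi'/M$ takes values in $[0,1-1/C]$ on $\Sigma$. The pointwise power $\chi^m$ has rank at most $(m+1)^C$ on each rectangle. Hence $1/\phi'=M^{-1}\sum_m\chi^m$ has Schur norm at most $C/M$ on $\Sigma$. Multiplying by the numerator finishes the proof. ∎

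Since $n_y(\sigma)-d(y,\sigma)$ is a type kernel, Lemma 2, applied for each $n$, gives
$$\|f(n_y(\sigma))\|_*\le C\|f\|_\infty\qquad(f\in\ell^\infty(\mathbb N)).\tag{2}$$

## 3. A contraction and a smoothed distance

Consider the complex of oriented chains, with orthonormal basis $e_\sigma=e_{a_0}\wedge\dots\wedge e_{a_q}$ for $\sigma\in\Delta$. It has bounded dimension. Let $\partial$ be its boundary operator, which is zero in degree $0$. Let $\Pi_y$ send every vertex $e_a$ to $e_y$ and vanish in positive degrees.

### The contraction

For $a\ne y$ put
$$F_y(a)=\{b:\ d(a,b)\le3\delta,\ d(y,b)\le\max(d(y,a)-\delta,0)\}.$$
If $d(y,a)=n>\delta$, $b\in F_y(a)$ and $c\in B(y,n)$, then (1) gives $d(b,c)\le\max\{d(a,c),4\delta\}$. Consequently, a simplex in $B(y,n)$ remains a simplex when we adjoin the sets $F_y(a)$ for all its vertices $a$ at distance $n$ from $y$. For $1\le n\le\delta$ this is clear as well.

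On $B(y,n)$, let $Q_ne_a$ be the mean of the $e_b$ with $b\in F_y(a)$ if $d(y,a)=n$, and let $Q_ne_a=e_a$ otherwise. Extend $Q_n$ to chains by exterior powers. Let $K_n$ be the normalized antisymmetrization, in $a_0,\dots,a_q$, of the prism operator
$$\sum_i(-1)^iQ_ne_{a_0}\wedge\dots\wedge Q_ne_{a_i}\wedge e_{a_i}\wedge\dots\wedge e_{a_q}.$$
These maps are well defined by the preceding paragraph. The map $Q_n$ is an augmentation-preserving chain map into the chains of $B(y,n-1)$, and $\partial K_n+K_n\partial=1-Q_n$. On the chains of $B(y,n-1)$ we have $Q_n=1$ and $K_n=0$.

For $n=n_y(\sigma)\ge1$ put $\rho_ye_\sigma=Q_ne_\sigma$ and $k_ye_\sigma=K_ne_\sigma$. Put $\rho_ye_y=k_ye_y=0$. Define
$$G_y=\sum_{j\ge0}\rho_y^j,\qquad h_y=k_yG_y.$$
On the chains of $B(y,n)$ we have $h_y=K_n+h_yQ_n$. Induction on $n$ gives
$$\partial h_y+h_y\partial=1-\Pi_y.\tag{3}$$

A *$y$-trajectory* is a sequence $\sigma_0,\dots,\sigma_j$ with all entries $\rho_y(\sigma_{i+1},\sigma_i)$ nonzero. Its weight is their product, and the entries of $G_y$ are sums of weights. The columns of $\rho_y$ have $\ell^1$-norm at most $1$, and $n_y$ strictly decreases along trajectories. So the entries of $G_y$ are bounded by $1$, and those of $h_y$ by $C$.

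Trajectories have bounded steps. They are therefore uniform quasi-geodesics, and they extend to uniform quasi-geodesics ending at $y$. The Morse lemma gives an integer $C_0$ with the following property.

**(T)** A $y$-trajectory lies within $C_0$ of any geodesic $[\sigma_0,y]$, and at Hausdorff distance at most $C_0$ from $[\sigma_0,\sigma_j]$.

In particular, for some $c_*\ge4\delta$,
$$h_y(\sigma',\sigma)\ne0\ \Longrightarrow\ (y|\sigma)_{\sigma'}\le c_*.\tag{4}$$

**Lemma 3.** *(a) For some $R_0$, the rows $G_y(\sigma',\cdot)$ and $h_y(\sigma',\cdot)$ depend on $y$ only through its $R_0$-type at $\sigma'$.*

*(b) For a $c$-cut $(U,V)$, the restrictions to $V$ of all these rows, with $\sigma'\in U$ and $y\in Y$, span a space of dimension at most $C_c$.*

*Proof.* (a) If $n_y(\sigma)>\delta$, then $\rho_ye_\sigma$ and $k_ye_\sigma$ depend only on $d(y,\cdot)$, modulo constants, on the $3\delta$-neighbourhood of the vertices of $\sigma$. By (T), all trajectories contributing to the row lie, with these neighbourhoods, in $\{v:(y|v)_{\sigma'}\le c'\}$ for a fixed $c'$.

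Let $y'\ne y$ have the same $R_0$-type, with $R_0$ large. By Lemma 1, the two distance functions differ by a constant on this set, and both are at least $R_0-2c'>\delta$ there. So each contribution for $y$ is an equal contribution for $y'$. The converse follows by symmetry.

(b) Let the cut be at $z$. By (T), every trajectory from $V$ to $U$ meets the set $N$ of simplices within a fixed distance of $z$. Splitting at the last visit to $N$ gives
$$G_y(\sigma',\sigma)=\sum_{\nu\in N}c_y(\sigma',\nu)\,G_y(\nu,\sigma)\qquad(\sigma'\in U,\ \sigma\in V),$$
with coefficients independent of $\sigma$. By (a), only boundedly many different rows $G_y(\nu,\cdot)$ occur. Finally, a row of $h_y$ is a combination of rows of $G_y$ at nearby simplices. ∎

### The smoothed distance

In degree zero, $\rho_z$ is the Markov chain that jumps from $a$ to a uniformly chosen point of $F_z(a)$. Let $m_z^j(a)$ be the law of its first position in $B(z,j)$. Put $M=3C_0+5\delta$ and $m_z=m_z^M$.

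**Lemma 4.** *There is $\kappa>0$ such that $\|m_z(a)-m_z(a')\|_1\le Ce^{-\kappa d(z,a)}$ for adjacent $a,a'$.*

*Proof.* For $j<d(z,a)$, let $\Xi_j$ be the union of the supports of $m_z^j(a)$ and $m_z^j(a')$. It lies in $\{j-3\delta<d(z,\cdot)\le j\}$. By (T), its diameter is bounded by an integer $C_1$.

Put $J=C_1+5\delta$, and let $j\ge J$ and $b,b'\in\Xi_j$. The vertices $w\in[z,b]$ and $w'\in[z,b']$ at distance $j-J+\delta$ from $z$ are at most $2\delta$ apart. They can be reached from $b,b'$ by boundedly many geodesic jumps with lengths in $[\delta,3\delta]$. The vertex of $[z,w]$ at distance $j-J$ from $z$ belongs to $F_z(w)\cap F_z(w')$.

Thus $m_z^{j-J}(b)$ and $m_z^{j-J}(b')$ have common mass at least some fixed $p>0$. The Markov property gives
$$\|m_z^{j-J}(a)-m_z^{j-J}(a')\|_1\le(1-p)\|m_z^j(a)-m_z^j(a')\|_1.$$
Iterate this down to level $M$. ∎

Let $w_{y,a}(z)$ be the probability that $(b|b')_z\le2C_0$, where $b,b'$ are independent with laws $m_z(y),m_z(a)$. This is symmetric in $y,a$. By (T), $w_{y,a}=1$ on $[y,a]$.

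Also by (T), we have $(b|y)_z\ge\min\{d(z,y),M-3\delta\}-C_0$, and likewise for $b',a$. Hence
$$(b|b')_z\ge\min\{(y|a)_z,M-3\delta\}-C_0-\delta.$$
So $w_{y,a}(z)=0$ unless $(y|a)_z\le c_1:=3C_0+\delta$. In particular, the support of $w_{y,a}$ meets each sphere about $y$ or $a$ in at most $C$ points.

With $n=d(y,a)$, we claim that
$$n+1\le\|w_{y,a}\|_1\le C(n+1),\tag{5}$$
$$\tfrac12d(y,y')-C_2\le\|w_{y,a}-w_{y',a}\|_1\le C_2\,d(y,y'),\tag{6}$$
and, when $d(y,y'),d(a,a')\le r$,
$$\|w_{y,a}-w_{y',a}-w_{y,a'}+w_{y',a'}\|_1\le C_r(n+1)e^{-\kappa n}.\tag{7}$$

Estimate (5) is immediate. The upper bound in (6) follows by summing Lemma 4 over the support, for adjacent $y,y'$. For (7), bilinearity in the two laws bounds the value at $z$ by $C_re^{-\kappa(d(y,z)+d(z,a))}\le C_re^{-\kappa n}$.

For the lower bound in (6), interchange $y,y'$ if necessary so that $(y'|a)_y\ge d(y,y')/2$. Every $z\in[y,a]$ with $d(y,z)<d(y,y')/2-c_1$ then has $w_{y,a}(z)=1$ and $w_{y',a}(z)=0$.

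Put $\bar w_{y,a}=w_{y,a}/\|w_{y,a}\|_1$ and
$$\theta(y,a)=\sum_z\bar w_{y,a}(z)\big(d(y,z)+d(z,a)\big).$$

**Lemma 5.** *The kernel $\theta$ is rational, and $0\le\theta-d\le C$. If $d(y,y'),d(a,a')\le r$, then*
$$|\theta(y,a)-\theta(y',a)-\theta(y,a')+\theta(y',a')|\le\frac{C_r}{d(y,a)+1}.$$

*Proof.* The bound on $\theta-d$ follows from the support of $w$.

By (5) and (6), the four measures $\bar w$ involved differ in $\ell^1$ by at most $C_r/(n+1)$. On their supports, all four integrands equal $n+O_r(1)$. So replacing all four measures by $\bar w_{y,a}$ costs at most $C_r/(n+1)$. After this replacement the alternating sum is zero.

By (5), it remains to show that $\sum_zw_{y,a}(z)$ and $\sum_zw_{y,a}(z)(d(y,z)+d(z,a))$ are tame. Let $(U,V)$ be a $c$-cut of vertices at $z_0$. Any contributing $z$ is within $C$ of $[y,z_0]\cup[z_0,a]$. Hence it lies in one of the sets
$$Z_1=\{z:(z|v)_{z_0}\le c+C\ \ \forall v\in V\},\qquad Z_2=\{z:(z|u)_{z_0}\le c+C\ \ \forall u\in U\}.$$
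For $b\in B(z,M)$ we have
$$m_z(a)(b)=1_{a=b}+\sum_{d(z,b')>M}\rho_z(b,b')\,G_z(b',a).$$
If $z\in Z_1$ and $a\in V$, the first term occurs only for $b$ within bounded distance of $z_0$. Apply Lemma 3(b), and tameness of $d$, to the cut formed by a bounded neighbourhood of $Z_1$ and $V$. It follows that all the functions $a\mapsto m_z(a)(b)$ and $a\mapsto d(z,a)$ on $V$, for $z\in Z_1$, lie in a single space of bounded dimension.

So the parts of our two sums over $Z_1$ have bounded rank on $U\times V$. The parts over $Z_2\setminus Z_1$ are treated symmetrically. ∎

From now on, $\theta(y,\sigma)$ denotes the mean of $\theta(y,a)$ over $a\in\sigma$. This kernel is again rational. Put
$$\beta(y,\sigma)=\theta(y,\sigma)-n_y(\sigma),\qquad \partial_y^\tau=e^{\tau\theta(y,\cdot)}\,\partial\,e^{-\tau\theta(y,\cdot)}.$$
Then $\beta$ is bounded and rational. Write $h_y=\sum_{m\ge0}h_y^{(m)}$, where $h_y^{(m)}$ lowers $n_y$ by exactly $m$.

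The objects $w,\beta,\partial^\tau,h^{(m)}$ do not depend on the order or the root, and they are natural under isometries. Each of their coefficients is determined by the metric on a ball whose radius is bounded in terms of the distances between the arguments.

## 4. A norm of slow exponential growth

Let $\mathcal H=\bigoplus_{y\in Y}H_y$ be any Hilbert space graded by $Y$. Let $\mathcal V_R\subset\mathcal H\otimes\ell^2(\Delta)$ be the closed span of the spaces $H_y\otimes e_\sigma$ with $n_y(\sigma)\le R$. Let $P_R$ be the projection onto it, and put $\mathcal V=\bigcup_R\mathcal V_R$.

A family of matrices $(T_y)$ acts as $\bigoplus_y1\otimes T_y$, and a kernel $\phi(y,\sigma)$ acts by multiplication. An operator $S$ on $\mathcal H$ acts as $S\otimes1$. It has *propagation at most $r$* if its blocks $S(y',y)$ vanish for $d(y,y')>r$. Put $\tau_1=\log(2D)$.

**Proposition 6.** *For every $\varepsilon>0$ there is a norm $\|\cdot\|'$ on $\mathcal V$ with the following properties. The constants may depend on $\varepsilon$, but not on $\mathcal H$. Here $S$ has propagation at most $r$, and $\tau,\tau'\in[0,\tau_1]$.*

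*(a) $\|\xi\|\le\|\xi\|'\le C_R\|\xi\|$ for $\xi\in\mathcal V_R$.*

*(b) $\|S\|'\le Ce^{\varepsilon r}\|S\|$.*

*(c) The degree projections, $\beta$ and $\partial^\tau$ have norm at most $C$, and $\|\partial^\tau-\partial^{\tau'}\|'\le C|\tau-\tau'|$.*

*(d) $\|[\partial^\tau,S](1-P_R)\|'\le C_r\|S\|/(R+1)$.*

*(e) $\|h^{(m)}\|'\le Ce^{-\varepsilon m/7}$.*

*For the Hilbert norm, (b)–(d) also hold, and $\|h^{(m)}\|\le CD^m$.*

*Proof.* Put $\eta=\varepsilon/7$. Call a family $T$ *basic* if
$$T_y(\sigma',\sigma)=e^{\eta d(\sigma',\sigma)}\phi_1(y,\sigma')\phi_2(\sigma',\sigma)\phi_3(y,\sigma)\,1_{(y|\sigma)_{\sigma'}\le c_*},\qquad\|\phi_i\|_*\le1.$$
Basic families preserve $\mathcal V$. We claim that there is $\Lambda$ such that
$$\|T_lS_l\cdots T_1S_1\xi\|\le C_R\,\Lambda^l\,\|\xi\|\prod_{i=1}^le^{\varepsilon r_i}\|S_i\|\tag{8}$$
whenever $\xi\in\mathcal V_R$, the $T_i$ are basic, and $S_i$ has propagation at most $r_i$.

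The vector on the left is the sum, over all $(y_i,\sigma_i)_{0\le i\le l}$, of
$$\prod_{i=1}^lT_{i,y_i}(\sigma_i,\sigma_{i-1})\cdot S_l(y_l,y_{l-1})\cdots S_1(y_1,y_0)\,\xi(y_0,\sigma_0)\otimes e_{\sigma_l}.$$
The *profile* of a term is the list of labels of $(y_0,\sigma_0)$ and of the pairs $(y_i,\sigma_{i-1})$, $(\sigma_i,\sigma_{i-1})$, $(y_i,\sigma_i)$ for $1\le i\le l$.

*Step 1: counting profiles.* Put $m_i=d(\sigma_i,\sigma_{i-1})$ and $L=R+\sum r_i+2c_*l$. In a nonzero term,
$$d(y_i,\sigma_i)\le d(y_{i-1},\sigma_{i-1})+r_i-m_i+2c_*,$$
so $\sum m_i\le L$. The profile is determined by $\lambda(y_0,\sigma_0)$ and the vectors
$$\lambda(y_i,\sigma_{i-1})-\lambda(y_{i-1},\sigma_{i-1}),\qquad\lambda(\sigma_i,\sigma_{i-1}),\qquad\lambda(y_i,\sigma_i)-\lambda(y_i,\sigma_{i-1}).$$
These have $\ell^1$-norms at most $2R$, $2r_i$, $2m_i$ and $2m_i$ respectively. They form $6l+2$ integers whose absolute values sum to at most $6L$. So the number of profiles of nonzero terms is at most
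$$e^{6\eta L}\Big(\sum_{k\in\mathbb Z}e^{-\eta|k|}\Big)^{6l+2}.$$
For a fixed such profile, the indicators in the $T_i$ equal $1$. The exponential factors are constant, with product at most $e^{\eta L}$.

*Step 2: eliminating the simplices.* Fix such a profile. By hyperbolicity, one of $(y_i|\omega)_{\sigma_i}$ and $(\sigma_{i-1}|\omega)_{\sigma_i}$ is at most $c_*+\delta$. Both numbers are determined by the profile. Let $v$ be $y_i$ or $\sigma_{i-1}$ accordingly.

Then $\sigma_i$ lies within $C$ of $[v,\omega]$, at a prescribed distance from $v$. Given $v$, there are at most $C$ such simplices. List them without repetition by $C$ partial functions of $v$. Likewise, list the possibilities for $\sigma_0$ by $C_R$ partial functions of $y_0$.

The sum for this profile splits into at most $C_RC^l$ sums over $y_0,\dots,y_l$ alone. In each of them, by induction on $i$, every $\sigma_i$ is a partial function of a *single* variable $y_{j(i)}$.

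*Step 3: estimating one sum.* Apart from the exponential factor, the scalar coefficient is a product of $3l$ kernels, each restricted to one label and pulled back by partial functions. Each factor is therefore either a function of one $y_j$ bounded by $1$, or a kernel $\langle p(y_j),q(y_{j'})\rangle$ with $j<j'$ and $\|p\|,\|q\|\le1$.

Give each factor of the second kind its own auxiliary Hilbert space. At stage $j$, tensor the component in $H_{y_j}$ with $p(y_j)$. At stage $j'$, contract that tensor factor with $q(y_{j'})$. These operations are block diagonal contractions. Reading the input $\xi(y_0,\sigma_0(y_0))$ is also a contraction, as is tensoring with $e_{\sigma_l}$ at stage $j(l)$.

The sum is thus a composition of contractions and the operators $S_i\otimes1$, applied to $\xi$. Its norm is at most $\|\xi\|\prod\|S_i\|$. Since $7\eta=\varepsilon$, the three steps prove (8).

*The norm.* Define
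$$\|\xi\|'=\sup\ \Lambda^{-l}\|T_lS_l\cdots T_1S_1\xi\|,$$
where the supremum is over all $l\ge0$ and all words as above with $\|S_i\|\le e^{-\varepsilon r_i}$. Then (a) holds, and $\|TS\|'\le\Lambda e^{\varepsilon r}\|S\|$ for every basic $T$.

Write $\partial=\sum_i\partial_i$ as a sum of signed face maps. A kernel with at most one nonzero entry in each column, of modulus at most $1$, has Schur norm at most $1$. Also $\|1\|_*\le C$. So the identity and the $\partial_i$ are bounded multiples of basic families, and multiplication operators satisfy
$$\|\phi\|'\le C\|\phi\|_*.\tag{9}$$
This proves (b) and, with Lemma 2, the bounds on $\beta$ and the degree projections.

Let $f_i\sigma$ be the $i$-th face of $\sigma$, or $\sigma$ itself if there is none. Then
$$\partial^\tau=\sum_i\partial_i\,e^{\tau\phi_i},\qquad\phi_i(y,\sigma)=\theta(y,f_i\sigma)-\theta(y,\sigma).$$
Each $\phi_i$ is bounded and rational, so $\|\phi_i\|_*\le C$. Since $\|\cdot\|_*$ is submultiplicative, (9) gives (c).

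For (d), partition $\{d\le r\}$ into $C_r$ graphs of partial bijections. The corresponding parts of $S$ have norm at most $\|S\|$. We may therefore assume that $S$ maps $H_y$ into $H_{t(y)}$, where $d(y,t(y))\le r$. Then
$$[\partial^\tau,S]=S\sum_i\partial_i\,e^{\tau\phi_i}(e^{\tau\chi_i}-1),\qquad\chi_i(y,\sigma)=\phi_i(t(y),\sigma)-\phi_i(y,\sigma).$$
Lemmas 5 and 2 give $\|\chi_i\|_{[n]}\le C_r/(n+1)$. The multiplier $1-P_R$ vanishes where $d(y,\sigma)\le R-4\delta$, and it has bounded $\|\cdot\|_*$-norm by (2). Now (9) gives (d).

For (e), number the $R_0$-types at each $\sigma'$. By Lemma 3,
$$h_y(\sigma',\sigma)=\sum_{t\le C}1_{\{y\text{ has type }t\text{ at }\sigma'\}}\ g_t(\sigma',\sigma),$$
with each $g_t$ bounded and tame. Let $h_{[j]}$ be the part of $h$ supported on $d(\sigma',\sigma)=j$. By Lemma 2 and (4), $e^{\eta j}h_{[j]}$ is a sum of boundedly many bounded multiples of basic families. Hence $\|h_{[j]}\|'\le Ce^{-\eta j}$.

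Write $\mathbf n$ for multiplication by $n_y(\sigma)$. By (4),
$$h^{(m)}=\sum_{|j-m|\le C}\frac1{2\pi}\int_0^{2\pi}e^{imt}\,e^{it\mathbf n}h_{[j]}e^{-it\mathbf n}\,dt.$$
Together with (2) and (9), this proves (e).

The proofs of (b)–(d) apply equally to the Hilbert norm. Finally, $h^{(m)}$ has bounded entries, supported on $d(\sigma',\sigma)\le m+C$. The Schur test gives $\|h^{(m)}\|\le CD^m$. ∎

## 5. An injectivity theorem in $K$-theory

Let $\mathcal G$ be second countable, Hausdorff and ample, with compact unit space $\Omega$. Let $\mathcal Y$ be a hyperbolic $\mathcal G$-bundle. Its bundles of balls are finite coverings of $\Omega$ with locally constant metric. So the natural constructions of Section 3 are equivariant and have locally constant coefficients.

Let $Z=Z(\mathcal Y)$ be the set of pairs $(u,\zeta)$, where $u\in\Omega$ and $\zeta$ is a kernel of negative type on $Y_u$ satisfying
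$$\tfrac12d-C_2\le\zeta\le C_2d.$$
Give $Z$ the weakest topology that makes continuous the projection to $\Omega$ and the functions
$$(u,\zeta)\mapsto\zeta(\alpha(u),\alpha'(u)),\tag{10}$$
where $\alpha,\alpha'$ are continuous sections of $\mathcal Y$.

Countably many sections cover $\mathcal Y$, and two sections that agree at a point agree near it. The functions (10) are bounded, and the conditions on $\zeta$ pass to pointwise limits. Hence $Z$ is compact and metrizable. Its fibres are convex, and $\mathcal G$ acts on it continuously and affinely.

The $\ell^1$ metric is of negative type. So by (6), each $a\in Y_u$ defines a point of $Z_u$ by
$$\zeta_a(y,y')=\|w_{y,a}-w_{y',a}\|_1.$$
The map $a\mapsto\zeta_a$ is continuous and equivariant. For a simplex $\sigma$, let $\zeta_\sigma$ be the mean of the $\zeta_a$ with $a\in\sigma$.

**Theorem 7.** *For every separable $\mathcal G$-algebra $A$, the natural map*
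$$\iota_*:K_*(A\rtimes_r\mathcal G)\to K_*\big((A\otimes_\Omega C(Z))\rtimes_r\mathcal G\big)$$
*is injective.*

*Proof.* By suspension it suffices to treat $K_0$. The fibrewise unitization $0\to A\to A^+\to C(\Omega)\to0$ is equivariantly split, so it remains split exact after taking reduced crossed products. We may therefore assume that $A$ is unital. Call the two crossed products $\mathcal B$ and $\mathcal B_Z$. We construct a left inverse $\Phi$ of $\iota_*$.

*Step 1: the module.* The spaces $\ell^2(\Delta(Y_u))$ of oriented chains form a Hilbert $C(\Omega)$-module with a unitary $\mathcal G$-action. Let $f\in C(Z)$ act on it by $e_\sigma\mapsto f(u,\zeta_\sigma)e_\sigma$. This representation is equivariant. Reduced descent gives a degree-preserving representation
$$\pi:\mathcal B_Z\to\mathcal L(E),\qquad E=\ell^2(\Delta)\otimes_{C(\Omega)}\mathcal B.$$
We also write $\pi$ for $\pi\iota$.

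The simplices contained in $B(o(u),R)$ span a finitely generated projective summand $E_R$, with projection $P_R$. We have $E_0=\mathcal B$. Taking $y=o(u)$ in each fibre defines adjointable operators $\beta,\partial^\tau,h^{(m)}$ on $E$.

For $u\in\Omega$, represent $A_u$ faithfully on a Hilbert space $H$. Let $\mathrm{Reg}_u$ be the regular representation of $\mathcal B$ on $\mathcal H=\ell^2(\mathsf s^{-1}(u))\otimes H$. These representations are jointly faithful. We have
$$E\otimes_{\mathrm{Reg}_u}\mathcal H=\bigoplus_{\mathsf sg=u}\ell^2(\Delta(Y_{\mathsf rg}))\otimes H\ \cong\ \mathcal H\otimes\ell^2(\Delta(Y_u)),$$
where the last map applies $g^{-1}$ to the summand indexed by $g$.

Grade $\mathcal H$ by $Y_u$, placing that summand at $y(g)=g^{-1}o(\mathsf rg)$. Then $P_R,\beta,\partial^\tau,h^{(m)}$ become the operators of Section 4. For $x\in C_c(\mathcal G,A)$, the operator $\pi(x)$ becomes $\mathrm{Reg}_u(x)\otimes1$. Its propagation is at most $\max_{\operatorname{supp}x}\ell_{\mathcal Y}$, because $d(y(g),y(g'))=\ell_{\mathcal Y}(gg'^{-1})$.

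*Step 2: three Banach algebras.* Fix $\varepsilon>0$, to be chosen in Step 4. Consider the operators $T\in\mathcal L(E)$ such that, for some $k$, both $T$ and $T^*$ map every $E_R$ into $E_{R+k}$. For such $T$, let $\|T\|'$ be the supremum over $u$ of the operator norms given by Proposition 6. Let $\mathcal D_0$ be the algebra of those $T$ with $\|T\|'<\infty$.

Let $\mathcal D'$ and $\mathcal D''$ be the completions of $\mathcal D_0$ for $\|\cdot\|'$ and $\max(\|\cdot\|,\|\cdot\|')$. Let $\mathcal J'$ and $\mathcal J''$ be the closures of the ideal $\bigcup_R\mathcal L(E_R)$. There are morphisms of pairs
$$(\mathcal L(E),\mathcal K(E))\longleftarrow(\mathcal D'',\mathcal J'')\longrightarrow(\mathcal D',\mathcal J').\tag{11}$$

By Proposition 6(a), all three norms are equivalent on each $\mathcal L(E_R)$. This algebra contains $\mathcal L(E_0)=\mathcal B$ as a full corner. By continuity of $K$-theory, the corner inclusion $j$ identifies $K_0$ of each of the three ideals with $K_0(\mathcal B)$, compatibly with (11).

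For compactly supported $x$, the operator $[\partial^\tau,\pi(x)]P_R$ lies in some $\mathcal L(E_{R'})$. So by Proposition 6(d), $[\partial^\tau,\pi(x)]$ belongs to each of the three ideals.

Put
$$h^\tau=e^{\tau\beta}\Big(\sum_me^{-\tau m}h^{(m)}\Big)e^{-\tau\beta}.$$
By Proposition 6, $\partial^\tau$ and $h^\tau$ are continuous paths in $\mathcal D'$ for $0\le\tau\le\tau_1$. At $\tau=\tau_1$ the series also converges in $\mathcal D''$ and in $\mathcal L(E)$.

Identities in these algebras can be checked on the spaces $\mathcal V_R$, where the series is finite. Conjugating (3) gives
$$(\partial^\tau)^2=0,\qquad\partial^\tau h^\tau+h^\tau\partial^\tau=1-\Pi^\tau,\qquad\Pi^\tau=P_0\Pi^\tau.\tag{12}$$
In particular, $\Pi^\tau$ lies in the relevant ideal.

*Step 3: the index.* Let $(\mathcal D,\mathcal J)$ be one of the three pairs. Let $q$ be a degree-preserving idempotent, and let $F\in q\mathcal Dq$ be odd and invertible in this corner modulo $\mathcal J$. Then $F$ identifies the even and odd parts of $q$ modulo $\mathcal J$, and so has an index $\operatorname{Ind}(q,F)\in K_0(\mathcal J)$.

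This index is natural, additive and homotopy invariant. It depends only on $F$ modulo $\mathcal J$, and it vanishes if $F$ is invertible. For an idempotent $e\in\mathcal J$ supported in degree zero, $\operatorname{Ind}(e,0)=[e]$.

Suppose that $q$ commutes with $\partial^\tau$ modulo $\mathcal J$. Put $\mathsf d=q\partial^\tau q$ and $\mathsf h=qh^\tau q$. By (12), modulo $\mathcal J$ we have
$$\mathsf d^2=0,\qquad\mathsf{dh}+\mathsf{hd}=q,\qquad(\mathsf d+\mathsf h)^2=q+\mathsf h^2.\tag{13}$$
Since $\mathsf h$ raises degree, it is nilpotent. So $I_\tau(q)=\operatorname{Ind}(q,\mathsf d+\mathsf h)$ is defined. No commutation between $q$ and $h^\tau$ is needed.

Let $f$ be one of the functions (10), and let $\sigma'$ be a face of $\sigma$. By (7), $f(u,\zeta_\sigma)-f(u,\zeta_{\sigma'})\to0$ uniformly as $n_{o(u)}(\sigma)\to\infty$. Hence $[\partial^{\tau_1},\pi(f)]$ is compact. By Stone–Weierstrass, these functions and $\iota(\mathcal B)$ generate $\mathcal B_Z$. Thus all of $\pi(\mathcal B_Z)$ commutes with $\partial^{\tau_1}$ modulo $\mathcal K(E)$.

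Applying the index to matrix projections, we obtain a homomorphism
$$\Phi:K_0(\mathcal B_Z)\to K_0(\mathcal B),\qquad\Phi[q]=I_{\tau_1}(\pi(q)).$$
It does not depend on $\varepsilon$.

*Step 4: the homotopy.* We show that $\Phi\iota_*[p]=[p]$ for every projection $p$ over $\mathcal B$. Replacing $A$ by a matrix algebra, we may assume $p\in\mathcal B$. Up to equivalence,
$$p=\tfrac12+(x-\tfrac12)\big(1+4(x^2-x)\big)^{-1/2},\tag{14}$$
where $x=x^*$ is compactly supported and $\|x^2-x\|\le1/8$.

Let $r=\max_{\operatorname{supp}x}\ell_{\mathcal Y}$, and choose $\varepsilon$ with $e^{2\varepsilon r}<2$. By Proposition 6(b), $\pi(x^2-x)$ has spectral radius at most $e^{2\varepsilon r}/8<1/4$ in $\mathcal D''$. So the binomial series in (14), evaluated at $\pi(x)$, converges to an idempotent $\tilde p\in\mathcal D''$.

Its image in $\mathcal L(E)$ is $\pi(p)$, and it commutes with every $\partial^\tau$ modulo $\mathcal J''$. Naturality in (11) and homotopy invariance in $\mathcal D'$ give
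$$\Phi\iota_*[p]=I_{\tau_1}(\tilde p)=I_0(\tilde p).$$

*Step 5: the index at $\tau=0$.* We work in $\mathcal D'$ and write $\Pi=\Pi^0$. The description in Step 1 shows that, for compactly supported $b$,
$$[\partial,\pi(b)]=0,\qquad\Pi\pi(b)=j(b)\Pi,\qquad\Pi j(b)=j(b),\qquad\Pi\partial=0.$$
By continuity, $[\partial,\tilde p]=0$, $\Pi\tilde p=j(p)\Pi$ and $\Pi j(p)=j(p)$.

Put $v=\tilde p\,j(p)$ and $v'=j(p)\Pi$. Then $v'v=j(p)$. Therefore $e=vv'=\tilde p\Pi\tilde p$ is an idempotent in $\mathcal J'$, supported in degree zero, with class $[p]$.

Put $\mathsf d=\tilde p\partial\tilde p$, $\mathsf h=\tilde ph^0\tilde p$ and $q=\tilde p-e$. We now have the exact identities
$$\mathsf d^2=0,\qquad\mathsf{dh}+\mathsf{hd}=q,\qquad e\mathsf d=\mathsf de=0.$$
The calculation (13) shows that $\mathsf d+q\mathsf hq$ is invertible in $q\mathcal D'q$. It agrees with $\mathsf d+\mathsf h$ modulo $\mathcal J'$. Hence
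$$I_0(\tilde p)=\operatorname{Ind}(q,\mathsf d+q\mathsf hq)+\operatorname{Ind}(e,0)=[p].\qquad∎$$

## 6. Proofs of the main theorems

### Proof of Theorem C

First assume that $\mathcal G$ is second countable and $A$ is separable. Put
$$Z=Z(\mathcal Y_1)\times_\Omega\dots\times_\Omega Z(\mathcal Y_k),\qquad A_Z=A\otimes_\Omega C(Z).$$
Naturality of assembly for $\iota:A\to A_Z$ gives
$$\iota_*\circ\mu_A=\mu_{A_Z}\circ\iota_*^{top}.\tag{15}$$

*The map $\iota_*$ is injective.* This follows from $k$ applications of Theorem 7.

*The map $\mu_{A_Z}$ is bijective.* For $g\in\mathcal G$ and $(\zeta_1,\dots,\zeta_k)\in Z_{\mathsf rg}$, put
$$\Psi(g,\zeta_1,\dots,\zeta_k)=\psi(g)+\sum_i\zeta_i\big(o_i(\mathsf rg),\,g\,o_i(\mathsf sg)\big).$$
This is a continuous function of negative type on $\mathcal G\ltimes Z$. It is proper, because $Z$ is compact and $\Psi\ge\psi+\frac12\sum\ell_{\mathcal Y_i}-C$. Apply (Q1) and (Q2).

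*The map $\iota_*^{top}$ is bijective.* The map $Z\to\Omega$ has the continuous section $u\mapsto(\zeta_{o_i(u)})_i$. Let $H$ be a compact open subgroupoid. Its range map is a finite covering, so averaging over $H$ gives a continuous $H$-equivariant section over $H^{(0)}$. Linear contraction onto this section shows that $\iota$ restricts to an $H$-equivariant homotopy equivalence. Apply (Q3).

By (15), the injective map $\iota_*$ is also surjective. Hence $\mu_A$ is bijective.

For the general case we use the reduction of [STY, §3]. Choose a countable inverse semigroup $\mathcal S$ of compact open bisections that covers $\mathcal G$ and contains $\Omega$. For each bundle, choose a countable $\mathcal S$-invariant covering family of sections with clopen domains, containing $o$.

Next choose a countable $\mathcal S$-invariant Boolean algebra of clopen subsets of $\Omega$ that contains all the sets
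$$\mathsf s(U\cap U')\quad(U,U'\in\mathcal S),\qquad\{u:d(\alpha(u),\alpha'(u))=n\},$$
where $\alpha,\alpha'$ are chosen sections of the same bundle. Take it large enough that every function $\psi\circ(\mathsf s|_U)^{-1}$ factors through its Stone space $\Omega'$.

Identify two arrows if they lie in a common $U\in\mathcal S$ and their sources have the same image in $\Omega'$. Identify points of each bundle in the same way, using the chosen sections. By the choice of the Boolean algebra, these are equivalence relations, and the resulting charts overlap in clopen sets.

The quotient $\mathcal G'$ is thus a second countable Hausdorff ample groupoid with $\mathcal G=\mathcal G'\ltimes\Omega$. The bundles descend with unchanged fibres, and $\psi$ descends. Properness persists, since the new sublevel sets are images of the old ones.

So the first case applies to $\mathcal G'$. Every $\mathcal G'$-algebra is the directed union of its separable invariant subalgebras, and both sides of the assembly map commute with this union. Hence $\mathcal G'$ satisfies the conjecture with all coefficients. By (Q2), so does $\mathcal G$. ∎

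### Proof of Theorems B and A

The groupoid $\mathcal G_\partial(X)$ is $\sigma$-compact, Hausdorff and ample, with compact unit space. Its arrows are the germs of partial translations of $X$ at free ultrafilters [STY].

Given a hyperbolic coordinate $f$, put
$$N_R=\{(x,v):d(fx,v)\le R\},\qquad\mathcal Y=\bigcup_R(\beta N_R\setminus N_R).$$
By bounded degree, $N_R$ is a finite disjoint union of graphs of partial functions on $X$. So $\mathcal Y\to\partial\beta X$ is a local homeomorphism, and each $\beta N_R\setminus N_R$ is compact and open in $\mathcal Y$.

The fibre over an ultrafilter $u$ is the ultralimit along $u$ of the target graph pointed at $f(x)$. It is a connected graph with the same degree bound, and it is $\delta$-hyperbolic by condition 2. The fibrewise distance is locally constant, and $f$ supplies the section $o$.

A partial translation $t$ acts by $(x,v)\mapsto(tx,v)$. By condition 1, this maps $N_R$ into some $N_{R'}$, apart from a finite set. It therefore defines a continuous isometric action of $\mathcal G_\partial(X)$ on $\mathcal Y$, with $\ell_{\mathcal Y}=\ell_f$. Theorem B now follows from Theorem C.

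For Theorem A, the identity map to the disconnected graph $\bigsqcup X_n$ is a hyperbolic coordinate. The sublevel sets of $\ell_{\mathrm{id}}$ are the coronas of the entourages $\{d\le R\}$, which are compact. Apply Theorem B with $\psi=0$. ∎
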